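\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}

\title[Rigidity of random right-angled Coxeter groups]{Isolated squares and the rigidity of sparse random right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W_\Gamma$ be the right-angled Coxeter group of an Erd\H{o}s--R\'enyi graph $\Gamma\in\G(n,p)$. As $p$ passes $n^{-1/2}$, the divergence of $W_\Gamma$ drops from exponential to quadratic. We determine the quasi-isometry class of $W_\Gamma$ throughout this transition and far below it. For $n^{-2/3}(\log n)^{10}\le p\le \frac14\sqrt{(\log n)/n}$, asymptotically almost surely every quasi-isometry of $W_\Gamma$ is at bounded distance from a left translation. Hence every group quasi-isometric to $W_\Gamma$ is, modulo a finite normal subgroup, a finite-index subgroup of $W_\Gamma$. If also $p\le n^{-1/2}(\log n)^{-2}$, then every homeomorphism of the Bowditch boundary is induced by a group element. Both results are proved by recovering the cells of the Davis complex from the pairing between its flats and its compactly supported cohomology.
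\end{abstract}

\maketitle

\section{Introduction}

This paper solves the quasi-isometric rigidity problem for random right-angled Coxeter groups in a range of densities containing the phase transition of square percolation.

The \emph{right-angled Coxeter group} (RACG) $W_\Gamma$ of a finite graph $\Gamma$ has a generator of order two for each vertex, with two generators commuting when they are adjacent. Classifying these groups up to quasi-isometry is a long-standing problem, surveyed in \cite{Dani}. Charney and Farber \cite{CF} began the study of $W_\Gamma$ when $\Gamma\in\G(n,p)$ is an Erd\H{o}s--R\'enyi random graph, and much of the later work has computed individual quasi-isometry invariants in this model.

The most studied invariant is divergence, which can be read off from $\Gamma$ by work of Behrstock, Hagen and Sisto \cite{BHS} and Levcovitz \cite{Lev}. Sharpening \cite{BFHS}, Behrstock, Falgas-Ravry and Susse \cite{BFS} showed that the divergence becomes quadratic at $p=\sqrt{\sqrt6-2}/\sqrt n$. Behrstock, \c{C}i\c{c}eksiz and Falgas-Ravry \cite{BCF} found an interval of cubic divergence just below this point, and proved that $W_\Gamma$ is asymptotically almost surely (a.a.s.) relatively hyperbolic for $p\le 1/(4\sqrt{n\log n})$. Morse boundaries were studied by Susse \cite{Susse}, and cubical coarse median structures in \cite{BCF2}.

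These results distinguish groups drawn at different densities. They do not say which groups are quasi-isometric to $W_\Gamma$, or even whether two samples with the same $n$ and $p$ are quasi-isometric. Our main theorem answers both questions when
\begin{equation}\label{eq:range}
n^{-2/3}(\log n)^{10}\le p\le \frac14\sqrt{\frac{\log n}{n}}.
\end{equation}

\begin{thm}[Quasi-isometric rigidity]\label{thm:main}
Let $p=p(n)$ satisfy \eqref{eq:range} and let $\Gamma\in\G(n,p)$. Then a.a.s.\ the following hold.
\begin{enumerate}[label=(\roman*)]
\item Every quasi-isometry $W_\Gamma\to W_\Gamma$ is at bounded distance from left multiplication by a unique element of $W_\Gamma$.
\item Every finitely generated group quasi-isometric to $W_\Gamma$ admits a homomorphism to $W_\Gamma$ with finite kernel and finite-index image.
\end{enumerate}
\end{thm}

\begin{cor}[Classification]\label{cor:class}
There is a class of graphs, a.a.s.\ containing $\Gamma\in\G(n,p)$ whenever \eqref{eq:range} holds, in which two graphs define quasi-isometric groups only if they are isomorphic. In particular, two independent random RACGs in this range are a.a.s.\ not quasi-isometric.
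\end{cor}

The range \eqref{eq:range} contains relatively hyperbolic groups, groups of quadratic divergence, and all the densities between them. Known rigidity theorems for RACGs include those coming from lattices in real hyperbolic space, as in Schwartz \cite{Sch}, and from Fuchsian buildings \cite{BP,BX}. Both rest on analysis on a very regular boundary, which is not available here. Quadratic divergence is also compatible with great flexibility: for planar graphs, Nguyen and Tran \cite{NT} show that it often leads to the geometry of a graph manifold.

In the relatively hyperbolic regime we obtain rigidity with no metric hypothesis at all. We use the canonical peripheral structure of \cite{BHS}, recalled in Section~\ref{sec:boundary}.

\begin{thm}[Topological rigidity]\label{thm:boundary}
Let $n^{-2/3}(\log n)^{10}\le p\le n^{-1/2}(\log n)^{-2}$ and let $\Gamma\in\G(n,p)$. Then a.a.s.\ every homeomorphism of the Bowditch boundary of $W_\Gamma$ is induced by an element of $W_\Gamma$.
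\end{thm}

Kapovich and Kleiner \cite{KK} constructed hyperbolic groups with this property. Theorem~\ref{thm:boundary} shows that it is typical in a natural random model. By contrast, at densities below $1/2$ in Gromov's model the boundary is the Menger curve \cite{DGP}, which is homogeneous.

The square-graph of \cite{BFS} has the non-edges of $\Gamma$ as its vertices, two of them being adjacent when they are the diagonals of an induced square. Quadratic divergence comes from its giant component. We derive rigidity from its smallest non-trivial components.

\begin{defn}
An induced square of $\Gamma$ is \emph{isolated} if each of its two diagonals has exactly two common neighbors in $\Gamma$. An edge of $\Gamma$ is \emph{free} if it lies in no triangle.
\end{defn}

In Definition~\ref{def:exp} we call a graph \emph{square-expanding} if its isolated squares and free edges satisfy three finite conditions. Theorem~\ref{thm:main} then splits into a geometric and a probabilistic statement.

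\begin{thm}[Rigidity criterion]\label{thm:criterion}
If $\Gamma$ is square-expanding, then every quasi-isometry of the Davis complex of $W_\Gamma$ is at bounded distance from a unique cubical automorphism. The bound depends only on $\Gamma$ and the quasi-isometry constants.
\end{thm}

\begin{thm}[Expansion of isolated squares]\label{thm:random}
If $p$ satisfies \eqref{eq:range}, then $\Gamma\in\G(n,p)$ is a.a.s.\ square-expanding.
\end{thm}

\subsection*{Organization of the paper}
Section~\ref{sec:notation} fixes notation and defines square-expanding graphs. Section~\ref{sec:ggt} reviews the Davis complex and deduces Theorem~\ref{thm:main} from Theorems~\ref{thm:criterion} and~\ref{thm:random}. Section~\ref{sec:strategy} states the concentration inequality we need and outlines the argument. Theorems~\ref{thm:criterion}, \ref{thm:random} and~\ref{thm:boundary} are proved in Sections~\ref{sec:criterion}, \ref{sec:random} and~\ref{sec:boundary}. Section~\ref{sec:end} discusses the remaining densities.

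\section{Graph-theoretic notation and square-expanding graphs}\label{sec:notation}

Let $\Gamma$ be a finite graph with vertex set $V$ and clique number $\omega$. The empty set counts as a clique. We write $N(v)$ for the set of neighbors of $v$, $\Gamma-K$ for the graph induced on $V\setminus K$, and $\Gamma^\circ$ for the spanning subgraph formed by the free edges. An isolated square is determined by either diagonal, and any three of its vertices include a diagonal. Therefore
\begin{equation}\label{eq:meet}
\text{two distinct isolated squares share at most one vertex or one edge.}
\end{equation}

A \emph{cochain} on a graph is a real function $z$ on ordered pairs of adjacent vertices with $z(a,b)=-z(b,a)$. We put $\|z\|^2=\sum z(a,b)^2$, counting each edge once. A \emph{gradient} is a cochain of the form $u(b)-u(a)$. A \emph{circulation} is a cochain with $\sum_b z(a,b)=0$ for all $a$. Every cochain is the sum of a gradient and a circulation. For a square $Q=abcd$, put
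\[z(Q)=z(a,b)+z(b,c)+z(c,d)+z(d,a),\]
which is well defined up to sign. If $z$ is a cochain on $\Gamma-K$, let $T(z)$ be the set of isolated squares $Q$ of $\Gamma$ that avoid $K$ and have $z(Q)\ne0$.

Given $D\ge2$, call a set $K\subseteq V$ \emph{removable} if
\begin{itemize}
\item every edge of $\Gamma-K$ lies in at least $0.9D$ isolated squares avoiding $K$, and
\item every cochain $z$ on $\Gamma-K$ with $|T(z)|\le1.2D$ is the sum of a gradient and a cochain supported on at most one edge.
\end{itemize}
For removable $K$, the condition $T(z)=\emptyset$ forces $z$ to be a gradient.

A non-empty set of edges is \emph{$t$-rich} if each member lies in at least $t$ isolated squares that contain another member.

\begin{defn}\label{def:exp}
The graph $\Gamma$ is \emph{square-expanding} if there are real numbers $D\ge2$ and $t,m\ge1$ with the following properties.
\begin{enumerate}[label=(E\arabic*)]
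\item\label{E1} Every edge lies in at most $1.1D$ isolated squares, and every clique is removable.
\item\label{E2} The free edges at any vertex form a $t$-rich set of size at most $m$. Every $(0.9t-\omega-1)$-rich set of at most $m$ edges contains more than $m/2$ edges with a common endpoint.
\item\label{E3} The graph $\Gamma^\circ$ has minimum degree greater than $\omega$, and $\Gamma^\circ-K$ is connected for every clique $K$ of $\Gamma$.
\end{enumerate}
\end{defn}

\section{Geometric group theory and isolated flats}\label{sec:ggt}

\subsection{Background}

We refer to \cite{DavisBook} for the following facts. For $I\subseteq V$, let $W_I$ be the subgroup generated by $I$. The \emph{Davis complex} $X$ is a locally finite CAT(0) cube complex whose $1$-skeleton is the Cayley graph of $W_\Gamma$. Each coset $gW_I$ spans a convex subcomplex, which we identify with the coset and say has \emph{type} $I$. The cells are the cosets whose type is a clique. Each wall (hyperplane) also has a type in $V$, and crossing walls have adjacent types.

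Every coset $gW_I$ has a unique shortest element, its \emph{base}. The set
\[K(g)=\{a\in V:|ga|<|g|\}\]
is a clique, and $g$ is the base of $gW_I$ exactly when $I\cap K(g)=\emptyset$.

A \emph{face} is a $2$-cell of $X$. It is \emph{free} if its type is a free edge, or equivalently if it lies in no $3$-cell. A \emph{flat} is a coset whose type is an induced square, so it is a plane tiled by faces. A flat is \emph{isolated} if its type is. Since $gW_I\cap gW_{I'}=gW_{I\cap I'}$, property \eqref{eq:meet} gives:
\begin{equation}\label{eq:flats}
\text{the intersection of two distinct isolated flats is contained in one face.}
\end{equation}

\begin{lem}\label{lem:parallel}
If two distinct flats are at finite Hausdorff distance, then they have the same type $Q$, and the type of any wall separating them is adjacent to all of $Q$. In particular, neither flat is isolated.
\end{lem}

\begin{proof}
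A wall crossing a flat has points of that flat arbitrarily far away on both sides. So the two flats are crossed by the same walls and have the same type. They are then disjoint convex subcomplexes, so some wall separates them. Any such wall crosses all the walls that cross both flats.
\end{proof}

Following Genevois \cite{Gen}, an induced subgraph is \emph{square-complete} if it contains every induced square of which it contains a diagonal. It is \emph{minsquare} if it is minimal among the square-complete subgraphs that contain an induced square.

\begin{thm}[{\cite[Theorem 1.1]{Gen}}]\label{thm:gen}
A quasi-isometry between RACGs sends each coset of minsquare type to within finite Hausdorff distance of a coset of minsquare type.
\end{thm}

Call a flat \emph{Morse} if its type is square-complete. Isolated flats are Morse. Conversely, a Morse flat containing a free face is isolated. Indeed, a third common neighbor of a diagonal would have to be adjacent to the whole square, and then no edge of the square would be free.

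\begin{cor}\label{cor:morse}
A quasi-isometry of $X$ sends each Morse flat to within finite Hausdorff distance of a Morse flat.
\end{cor}

\begin{proof}
Theorem~\ref{thm:gen} gives a coset of minsquare type $\Lambda$ which is quasi-isometric to a plane. Let $Q\subseteq\Lambda$ be an induced square. Both $W_Q$ and $W_\Lambda$ have quadratic growth, so $W_Q$ has finite index in $W_\Lambda$. Applying Lemma~\ref{lem:parallel} to $W_Q$ and $xW_Q$ shows that each $x\in\Lambda\setminus Q$ is adjacent to all of $Q$. Any two such vertices are adjacent, since $W_\Lambda$ does not contain $\mathbb Z^3$. The only non-edges of $\Lambda$ are thus the diagonals of $Q$. Hence $Q$ is square-complete, and $\Lambda=Q$ by minimality.
\end{proof}

\subsection{Proof of quasi-isometric rigidity for random RACGs}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:class} from Theorems~\ref{thm:criterion} and~\ref{thm:random}]
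A.a.s.\ $\Gamma$ is square-expanding and has no non-trivial automorphism; for the latter see \cite[Chapter 9]{Bol}. At each vertex of $X$, a cubical automorphism permutes the types of the incident $1$-cells by an automorphism of $\Gamma$. It therefore preserves types and is a left translation. Theorem~\ref{thm:criterion} now gives (i).

Let $G$ be quasi-isometric to $W_\Gamma$. Conjugating the left translations of $G$ gives quasi-isometries $f_g$ of $X$ with uniform constants. Each $f_g$ is uniformly close to a unique element $\psi(g)\in W_\Gamma$, and uniqueness makes $\psi$ a homomorphism. The map $g\mapsto f_g(1)$ is a quasi-isometry, hence so is $\psi$. This proves (ii).

For the corollary, take the class of graphs satisfying (i). For these graphs, the group of quasi-isometries of $W_\Gamma$ modulo bounded distance is isomorphic to $W_\Gamma$, and $W_\Gamma$ determines $\Gamma$ by \cite{Rad}. Finally, two independent samples a.a.s.\ have different numbers of edges.
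\end{proof}

\section{Matrix concentration and proof strategy}\label{sec:strategy}

\subsection{Matrix concentration}

From now on $L=\log n$, and $n$ is large whenever it denotes the order of a random graph. Matrices carry the operator norm.

Let $H$ be a bounded real symmetric matrix that is a function of finitely many independent random variables. Let $H^{(i)}$ be the result of resampling the $i$th variable, and put
\[\mathbf V=\tfrac12\sum_i\E'\bigl(H-H^{(i)}\bigr)^2,\]
where $\E'$ averages over the resampled variable only.

\begin{prop}[{Paulin--Mackey--Tropp \cite[Section 4.2]{PMT}}]\label{prop:pmt}
For every integer $k\ge1$, we have $\E\tr(H-\E H)^{2k}\le(4k-2)^k\,\E\tr\mathbf V^k$.
\end{prop}

\begin{cor}\label{cor:conc}
Suppose $H$ has order at most $n$, that $\|\mathbf V\|\le n^4$ always, and that $\|\mathbf V\|\le s$ with probability at least $1-e^{-L^3}$, where $s\ge1$. Then $\|H-\E H\|\le L\sqrt s$ with probability at least $1-n^{-10}$.
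\end{cor}

\begin{proof}
For $k=\lceil L\rceil$ we have $\E\tr\mathbf V^k\le n(s^k+n^{4k}e^{-L^3})\le2ns^k$. By Markov's inequality the failure probability is at most $2n(4k/L^2)^k\le n^{-10}$.
\end{proof}

We also use this for scalars, viewed as matrices of order one.

\subsection{Proof strategy}

A class in the compactly supported cohomology $H^2_c(X;\mathbb R)$ can be evaluated on a flat. A quasi-isometry acts on $H^2_c$ and permutes the Morse flats up to finite Hausdorff distance. So it preserves the \emph{number} of Morse flats, counted in this sense, on which a class is non-zero. This integer is preserved exactly, however large the quasi-isometry constants are.

The indicator of a free face is a cocycle, and it is non-zero on about $D$ isolated flats. Condition \ref{E1} will show that, up to scalars, no other non-zero class is seen by so few. Hence quasi-isometries permute the free faces. Conditions \ref{E2} and \ref{E3} then recover the $1$-cells and the vertices. In each of the three steps we pass from $X$ to $\Gamma$ by looking at a cell whose base is as long as possible.

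In $\G(n,p)$ an edge lies in about $n^2p^3e^{-2np^2}$ isolated squares, which explains the order of magnitude of both ends of \eqref{eq:range}. We prove \ref{E1} by a spectral argument. For squares, unlike triangles, expansion around each vertex is not enough. We must also control the operator that moves an edge to the opposite side of a square, and we do so by comparing the numbers of prisms and M\"obius ladders.

Several ingredients have precedents. Cashen and Macura \cite{CM} obtain rigidity of line patterns in free groups from cut sets of minimal size, and our count of flats is an analogue one dimension higher. Filtering cochains by the length of the base is the method behind Davis's computation of $H^*_c(X)$ \cite{Davis98}; compare also \cite{BB}. The spectral argument is a form of Garland's method \cite{Gar}, which Kahle \cite{Kahle} applied to random flag complexes.

\section{From flats to automorphisms: proof of Theorem~\ref{thm:criterion}}\label{sec:criterion}

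Throughout this section $\Gamma$ is square-expanding, with parameters $D,t,m$.

\subsection{Classes detected by few flats}

Let $C^k_c$ be the space of finitely supported real cellular $k$-cochains on $X$. Orient all faces and flats arbitrarily, and let $\one_\sigma\in C^2_c$ be the indicator of the face $\sigma$. For $c\in C^2_c$ and a flat $F$, let $\langle c,F\rangle$ be the sum of $c$ over the faces of $F$, oriented compatibly with $F$. This pairing vanishes on $\delta C^1_c$. We say that $F$ \emph{detects} $c$ if $\langle c,F\rangle\ne0$.

The exceptional family in the next statement is needed only in Section~\ref{sec:boundary}.

\begin{prop}\label{prop:code}
Let $\mathcal E$ be a family of isolated flats, at most $0.1D$ of which pass through any one vertex. If $c\in C^2_c\setminus\delta C^1_c$ is detected by at most $1.1D$ isolated flats outside $\mathcal E$, then $c\in\alpha\one_\sigma+\delta C^1_c$ for a unique face $\sigma$ and some $\alpha\ne0$.
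\end{prop}

\begin{proof}
Consider the bases of the faces in the support of $c$. Choose $c$ within its coset of $\delta C^1_c$ to minimize first the greatest length of a base, and then the number of bases of that length. Let $g$ be a base of greatest length.

The faces based at $g$ correspond to the edges of $\Gamma-K(g)$. Define a cochain $z$ on this graph by letting $z(a,b)$ be the value of $c$ on the face with oriented boundary $g,ga,gab,gb$. Suppose that $z$ is the gradient of a function $u$. Let $\beta\in C^1_c$ take the value $-u(a)$ on the $1$-cell from $g$ to $ga$, for each $a\notin K(g)$, and vanish elsewhere. Then $c-\delta\beta$ vanishes on the faces based at $g$. All other faces in the support of $\delta\beta$ contain $g$, so they have shorter bases. This contradicts the choice of $c$. Hence $z$ is not a gradient.

Let $Q$ be an isolated square avoiding $K(g)$. The flat $gW_Q$ has base $g$, and its faces not containing $g$ have longer bases. Therefore $\langle c,gW_Q\rangle=\pm z(Q)$. It follows that $|T(z)|\le1.2D$. By \ref{E1}, $z$ is a gradient plus a non-zero cochain supported on one edge. Let $\sigma$ be the corresponding face at $g$. There is then an $\alpha\ne0$ such that
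\[\langle c,F\rangle=\langle\alpha\one_\sigma,F\rangle\ne0\]
for at least $0.9D$ isolated flats $F$ through $g$. At least $0.8D$ of these lie outside $\mathcal E$.

In particular, every element of $C^2_c\setminus\delta C^1_c$ is detected by at least $0.8D$ isolated flats outside $\mathcal E$. But $c-\alpha\one_\sigma$ is detected by at most $2(1.1D-0.8D)=0.6D$ of them, so it lies in $\delta C^1_c$. Uniqueness holds because, by \eqref{eq:flats}, $\sigma$ is the intersection of the isolated flats that detect $c$.
\end{proof}

\subsection{Recovering the complex from its free faces}

Call a non-empty finite set of free faces \emph{$s$-rich} if each member lies in at least $s$ isolated flats that contain another member. The \emph{star} $\St(e)$ of a $1$-cell $e$ is the set of free faces containing $e$. By \ref{E2}, it is $t$-rich and has at most $m$ members. It has at least two members, so it determines $e$.

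\begin{lem}\label{lem:star}
Every $0.9t$-rich set of at most $m$ free faces is contained in a star.
\end{lem}

\begin{proof}
We first claim that every $(0.9t-1)$-rich set $A$ with $|A|\le m$ has more than $m/2$ members in one star. Let $g$ be a longest base of a member of $A$, and let $A_g$ be the set of members based at $g$. Take $\sigma\in A_g$. By \eqref{eq:meet}, at most $\omega$ isolated flats through $\sigma$ have a type meeting $K(g)$. The others have base $g$, so every member of $A$ that they contain is in $A_g$. Thus the types of the members of $A_g$ form a $(0.9t-\omega-1)$-rich set of edges, and \ref{E2} proves the claim.

Now let $A$ be $0.9t$-rich with $|A|\le m$, and choose $e$ with $|A\cap\St(e)|>m/2$. By \eqref{eq:flats}, a face not containing $e$ lies in at most one isolated flat that contains $e$. So $A\setminus\St(e)$ is either empty or $(0.9t-1)$-rich. It has fewer than $m/2$ members, so by the claim it is empty.
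\end{proof}

\begin{prop}\label{prop:rebuild}
Let $\phi$ be a permutation of the free faces such that $\phi$ and $\phi^{-1}$ send stars to $0.9t$-rich sets. Then $\phi$ is induced by a cubical automorphism of $X$.
\end{prop}

\begin{proof}
Given a $1$-cell $e$, Lemma~\ref{lem:star} provides $e'$ and $e''$ with $\phi(\St(e))\subseteq\St(e')$ and $\phi^{-1}(\St(e'))\subseteq\St(e'')$. Then $\St(e)\subseteq\St(e'')$, so $e=e''$ and both inclusions are equalities. Setting $\phi(e)=e'$ defines a permutation of the $1$-cells that preserves incidence with free faces.

Let $x$ be a vertex of $X$, and let $B$ be the image of the set of $1$-cells at $x$. Then $|B|=|V|$, and every free face containing a member of $B$ contains a second one. Let $g$ be a longest base of a member of $B$. Suppose that $\{g,ga\}\in B$ and that $ab$ is an edge of $\Gamma^\circ-K(g)$. The two $1$-cells of the face $gW_{\{a,b\}}$ that miss $g$ have longer bases, so $\{g,gb\}\in B$. Since $\Gamma^\circ-K(g)$ is connected, $B$ contains $\{g,ga\}$ for every $a\notin K(g)$. Hence at most $\omega$ members of $B$ miss $g$.

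Suppose that $e\in B$ misses $g$. It lies in at least $\omega+1$ free faces, and any two of these meet exactly in $e$. At least $\omega$ of them therefore miss $g$, and they supply $\omega$ further members of $B$ that miss $g$. This is a contradiction. So $B$ is the set of $1$-cells at $g$, and we put $\phi(x)=g$.

The same argument applies to $\phi^{-1}$, so we have an automorphism of the Cayley graph. It extends to $X$, because a CAT(0) cube complex is determined by its $1$-skeleton. It agrees with $\phi$ on free faces, because a face is determined by its $1$-cells.
\end{proof}

\subsection{Quasi-isometries permute the free faces}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $f$ be a quasi-isometry of $X$ with quasi-inverse $\bar f$. Since $X$ is a finite-dimensional CAT(0) cube complex, we may assume that both are continuous, after moving them by a distance controlled by their constants. Geodesic homotopies show that they are mutually inverse proper homotopy equivalences. Thus $\bar f^*$ is an automorphism of $H^2_c(X;\mathbb R)$.

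For a Morse flat $F$, let $F'$ denote any Morse flat at finite Hausdorff distance from $f(F)$. By Corollary~\ref{cor:morse} such flats exist, and every Morse flat arises in this way. Projecting onto $F$ shows that $\bar f|_{F'}$ is properly homotopic to a continuous quasi-isometry $F'\to F$. This is a proper homotopy equivalence of planes, so it has degree $\pm1$. Hence
\begin{equation}\label{eq:pairing}
\langle\bar f^*c,F'\rangle=\pm\langle c,F\rangle\qquad\text{for all }c\in H^2_c(X;\mathbb R).
\end{equation}

Let $\sigma$ be a free face, so that $\one_\sigma$ is a cocycle. The Morse flats detecting it are exactly the isolated flats containing $\sigma$, and there are between $2$ and $1.1D$ of them. By \eqref{eq:pairing} and Lemma~\ref{lem:parallel}, the non-zero class $\bar f^*[\one_\sigma]$ is detected by at most $1.1D$ isolated flats. Proposition~\ref{prop:code}, with $\mathcal E=\emptyset$, shows that it is represented by a multiple of $\one_{\phi(\sigma)}$ for a unique face $\phi(\sigma)$. This face is free, because its indicator is a cocycle. Exchanging $f$ and $\bar f$ shows that $\phi$ is a permutation of the free faces.

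If $F$ is an isolated flat containing a free face $\sigma$, then \eqref{eq:pairing} gives $\phi(\sigma)\subseteq F'$, and so $F'$ is isolated. Distinct flats $F$ give distinct flats $F'$, by Lemma~\ref{lem:parallel}. Hence $\phi$ sends $t$-rich sets to $t$-rich sets, and so does $\phi^{-1}$. By Proposition~\ref{prop:rebuild}, $\phi$ is induced by a cubical automorphism.

We now compare $\phi$ with $f$. Take two distinct isolated flats $F_1,F_2$ through $\phi(\sigma)$. Both detect $\bar f^*[\one_\sigma]$, so both meet $\bar f^{-1}(\sigma)$. There are thus vertices $x_i\in F_i$ within a controlled distance of $f(\sigma)$. Consider the median of $x_1$, $x_2$ and a vertex of $\phi(\sigma)$. It lies on a geodesic of the Cayley graph from $x_1$ to $x_2$, and by convexity it lies in $F_1\cap F_2=\phi(\sigma)$. So $\phi(\sigma)$ is within a controlled distance of $f(\sigma)$. Every vertex lies in a free face, and the required bound follows.

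Finally, an automorphism at bounded distance from the identity preserves each isolated flat, by Lemma~\ref{lem:parallel}. It then preserves each face, hence each $1$-cell and each vertex. This proves uniqueness.
\end{proof}

\section{Isolated squares in the random graph: proof of Theorem~\ref{thm:random}}\label{sec:random}

Assume \eqref{eq:range}, let $\Gamma\in\G(n,p)$, and set
\[d=np,\quad \mu=np^2,\quad \theta=e^{-\mu},\quad \rho=\mu\theta^2,\quad D=\rho d,\quad \eta=\theta D/L^2.\]
We have $d\ge n^{1/3}$, $\mu\le L/16$, $\theta\ge n^{-1/16}$ and $\rho\le1$. Treating the cases $\mu\le1$ and $\mu>1$ separately gives $\theta^3\sqrt{d\mu}\ge e^{-3}L^{15}$. Consequently
\begin{equation}\label{eq:scales}
\theta D=\Omega(L^{30})\qquad\text{and}\qquad L^5\sqrt{d\mu}=o(\eta).
\end{equation}

\begin{lem}\label{lem:basic}
A.a.s.\ $\omega\le5$, all degrees are within $L\sqrt d$ of $d$, any two vertices have at most $2L$ common neighbors, and every set $U$ of at most $3d$ vertices spans at most $L^2|U|/2$ edges.
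\end{lem}

\begin{proof}
The statement on degrees follows from Chernoff's bound. The other three fail with probability at most $n^6p^{15}$, $n^2(e\mu/2L)^{2L}$ and $\sum_{1\le u\le3d}n^u(eup/L^2)^{L^2u/2}$ respectively. All three bounds tend to zero.
\end{proof}

\subsection{Local spectral estimates}

Write $\mathbf J$ for an all-ones matrix. Suppose that a graph on $k$ vertices has adjacency matrix within $\varepsilon$ of $\gamma\mathbf J$ and minimum degree at least $\gamma k-\varepsilon$. Evaluating the matrix on the indicator of a set $S$ with $|S|\le k/2$ shows that
\begin{equation}\label{eq:mixing}
\text{at least }(\gamma k/2-2\varepsilon)|S|\text{ edges leave }S.
\end{equation}

\begin{lem}\label{lem:free}
A.a.s.\ every degree of $\Gamma^\circ$ is $(1+o(1))\theta d$, and $\Gamma^\circ-K$ is connected whenever $|K|\le10L$.
\end{lem}

\begin{proof}
Let $H$ be the adjacency matrix of $\Gamma^\circ$, as a function of the edge indicators of $\Gamma$. Its off-diagonal entries have mean $p(1-p^2)^{n-2}=(1+o(1))\theta p$. Resampling the pair $xy$ changes its state with probability at most $\one_{xy\in E(\Gamma)}+p$. It affects only entries whose row and column both lie in $R_{xy}=\{x,y\}\cup(N(x)\cap N(y))$. So $\mathbf V$ is bounded above, in the semidefinite order, by the diagonal matrix with entries
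\[\sum_{xy:\ a\in R_{xy}}\bigl(\one_{xy\in E(\Gamma)}+p\bigr)|R_{xy}|^2\qquad(a\in V).\]
The same sum bounds $\mathbf V$ when $H$ is replaced by the degree of $a$ in $\Gamma^\circ$.

With probability at least $1-e^{-L^3}$, all degrees of $\Gamma$ are at most $2d$ and no pair has more than $L^3$ common neighbors. The sum is then at most $(3d+dL^3+2d\mu)(L^3+2)^2=O(dL^9)$. By Corollary~\ref{cor:conc}, a.a.s.\ $H$ and all the degrees are within $L^6\sqrt d=o(\theta d)$ of their means. By \eqref{eq:mixing}, at least $\theta d|S|/3$ free edges leave any set $S$ with $|S|\le n/2$. At most $10L|S|$ of these end in $K$, which proves connectivity.
\end{proof}

For $v\in V$, let $G_v$ be the graph on $N(v)$ in which $a$ and $b$ are adjacent when $avb$ is a path in an isolated square. Let $A_v$ be its adjacency matrix, and let $N^\circ(v)$ be the set of neighbors of $v$ in $\Gamma^\circ$.

\begin{lem}\label{lem:links}
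A.a.s.\ the following hold for all $v\in V$ and $a\in N(v)$:
\begin{enumerate}[label=(\roman*)]
\item $\|A_v-\rho\mathbf J\|\le\eta$;
\item the degree of $a$ in $G_v$, which is the number of isolated squares containing $va$, is within $\eta$ of $D$;
\item in $G_v$, the vertex $a$ has at least $\rho|N^\circ(v)|-\eta$ neighbors in $N^\circ(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $v$, and condition on $N=N(v)$ and on the graph induced on $N$. This determines $N^\circ(v)$. By Lemma~\ref{lem:basic} we need only consider outcomes in which $\bigl||N|-d\bigr|\le L\sqrt d$ and the induced graph has maximum degree at most $2L$.

For the $r=n-1-|N|$ vertices $w\notin N\cup\{v\}$, the sets $S_w=N(w)\cap N$ are independent $p$-random subsets of $N$. For distinct $a,b\in N$, let $Y_{ab}=1$ if exactly one $S_w$ contains $\{a,b\}$ and that set equals $\{a,b\}$. Let all other entries of $Y$ be zero. Then $Y$ agrees with $A_v$, except possibly at pairs that are adjacent or have a common neighbor in $N$. Each row has at most $5L^2=o(\eta)$ such entries. It therefore suffices to prove the three estimates for $Y$, with error $o(\eta)$.

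The off-diagonal entries of $Y$ have mean
\[rp^2(1-p)^{|N|-2}(1-p^2)^{r-1}=\rho\bigl(1+O(n^{-1/5})\bigr),\]
and $|N|=d(1+O(n^{-1/7}))$. Since $n^{-1/7}D=o(\eta)$, the estimates hold for $\E Y$.

Replacing $S_w$ by $S'_w$ changes only off-diagonal entries inside $S_w$ or inside $S'_w$, each by at most one. For every vector $x$ it follows that
\[\|(Y-Y^{(w)})x\|^2\le2(|S_w|-1)^2\sum_{a\in S_w}x_a^2+2(|S'_w|-1)^2\sum_{a\in S'_w}x_a^2.\]
Hence $\|\mathbf V\|\le\max_a(U_a+\E U_a)$, where $U_a=\sum_{w:\,a\in S_w}(|S_w|-1)^2\le n^3$. The same bound holds for the scalar $\sum_{b\in S}Y_{ab}$, for any fixed $a\in N$ and $S\subseteq N$.

The number of $w$ with $a\in S_w$ and $|S_w|\ge2$ is binomial with mean at most $2d\mu$. So with probability at least $1-e^{-L^3}$, this number is at most $3d\mu$ for every $a$, and every $S_w$ has size at most $L^3$. In that case $\|\mathbf V\|\le7L^6d\mu$. By Corollary~\ref{cor:conc} and \eqref{eq:scales}, each quantity in question is within $o(\eta)$ of its mean with probability at least $1-n^{-10}$. A union bound over $v$ and $a$ finishes the proof.
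\end{proof}

\subsection{Prisms and M\"obius ladders}

Define a symmetric operator $M$ on cochains by $(Mz)(a,b)=\sum z(a',b')$, where the sum is over all $(a',b')$ such that $abb'a'$ is an isolated square.

\begin{lem}\label{lem:ladder}
A.a.s.\ $\|M\|\le\bigl(1-\frac1{3L}\bigr)D$.
\end{lem}

\begin{proof}
Let $\ell=2\lceil L\rceil$. Consider sequences of \emph{rungs} $(a_i,b_i)$, $0\le i\le\ell$, in which each $a_ib_ib_{i+1}a_{i+1}$ is an isolated square. Let $N_+$ count those with $(a_\ell,b_\ell)=(a_0,b_0)$, and let $N_-$ count those with $(a_\ell,b_\ell)=(b_0,a_0)$. Cochains form the $(-1)$-eigenspace of reversal on the space of functions on directed edges. Therefore
\[\|M\|^\ell\le\tr M^\ell=\tfrac12(N_+-N_-).\]
We shall show that $\E N_-\ge(1-o(1))D^\ell$ and $\E N_+\le(1+o(1))D^\ell$. Markov's inequality then gives $\|M\|^\ell\le D^\ell/e$ a.a.s., which implies the lemma.

Fix at most $2\ell$ vertices and $2s\le2\ell$ distinct pairs among them. Another vertex is a common neighbor of at least one of these pairs with probability $2sp^2+O(\ell^2p^3)$. Since $\ell^2np^3=o(1)$, the probability that no other vertex is such a common neighbor equals
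\begin{equation}\label{eq:isolation}
(1+o(1))\theta^{2s},
\end{equation}
uniformly. This event is independent of the edges among the fixed vertices.

Now fix $2\ell$ distinct vertices in order. They induce the M\"obius ladder described by $N_-$ with probability $(1-o(1))p^{3\ell}$. If in addition none of its $2\ell$ diagonals has an outside common neighbor, then all $\ell$ squares are isolated. So $\E N_-\ge(1-o(1))(n^2p^3\theta^2)^\ell=(1-o(1))D^\ell$.

For $N_+$, sort the sequences by their \emph{pattern}, which records the equalities among the $2\ell$ entries $a_i,b_i$ with $i\in\mathbb Z/\ell$. Suppose a pattern has $2\ell-r$ distinct vertices, $j$ distinct edges and $s$ distinct squares, and define its \emph{weight} to be $n^{2\ell-r}p^j\theta^{2s}$. It can occur only if each square has four distinct vertices and distinct squares have distinct diagonals. By \eqref{eq:isolation}, it then contributes at most $1+o(1)$ times its weight to $\E N_+$. The pattern with $r=0$ has weight $D^\ell$. We claim that every pattern has weight at most $D^{\ell-r/4}$.

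First consider an open ladder with $k+1$ rungs and $2k+2-r$ distinct vertices, with weight defined in the same way. Build it one rung at a time, starting from the weight $n^2p$ of a single rung. A rung with two new vertices multiplies the weight by $D$. A rung with one new vertex brings at least two new edges and a new square, so it multiplies the weight by at most $\rho\le1$. A rung with no new vertex does not increase the weight. At most $k-r/2$ steps are of the first kind, so the weight is at most
\begin{equation}\label{eq:open}
n^2pD^{k-r/2}.
\end{equation}

If $r\ge\ell/4$, forget the last square and apply \eqref{eq:open} with $k=\ell-1$. The claim follows because $D^{r/4}\ge D^{\ell/16}\ge n^2$.

If $r<\ell/4$, then fewer than $\ell/2$ entries are involved in an equality. So there are two consecutive rungs whose four vertices each occur only once. Deleting one of these rungs removes two vertices, five distinct edges and two distinct squares, and leaves an open ladder with $k=\ell-2$. The weight is thus at most $n^2p^5\theta^4\cdot n^2pD^{\ell-2-r/2}=D^{\ell-r/2}$. This proves the claim.

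There are at most $(2\ell)^{2r}$ patterns with a given $r$. By \eqref{eq:scales} we have $\sum_{r\ge1}(4\ell^2D^{-1/4})^r=o(1)$, and the bound on $\E N_+$ follows.
\end{proof}

\subsection{Verifying the three conditions}

We now assume the conclusions of Lemmas~\ref{lem:basic}--\ref{lem:ladder}.

\begin{lem}\label{lem:removable}
Every set $K$ of at most $\sqrt D$ vertices is removable.
\end{lem}

\begin{proof}
Let $y$ be a circulation on $\Gamma$. Write $y_v=(y(v,a))_{a\in N(v)}$, and let $D_{ab}$ be the number of isolated squares containing the edge $ab$. Expand $y(Q)^2$ and separate the products of adjacent sides from those of opposite sides. Summing over the isolated squares gives
\[\sum_Qy(Q)^2=\sum_{ab\in E(\Gamma)}D_{ab}\,y(a,b)^2-\sum_v\langle y_v,A_vy_v\rangle-\langle y,My\rangle.\]
We have $\mathbf Jy_v=0$ and $\sum_v\|y_v\|^2=2\|y\|^2$. So Lemmas~\ref{lem:links} and~\ref{lem:ladder} yield
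\begin{equation}\label{eq:gap}
\sum_Qy(Q)^2\ge\Bigl(\frac D{3L}-3\eta\Bigr)\|y\|^2\ge\frac D{4L}\|y\|^2.
\end{equation}

By \eqref{eq:meet}, each edge of $\Gamma-K$ lies in at least $D-\eta-\sqrt D\ge0.9D$ isolated squares avoiding $K$. Now let $z$ be a cochain on $\Gamma-K$ with $|T(z)|\le1.2D$. Call an edge \emph{heavy} if it lies in more than $\sqrt D$ members of $T(z)$. There are at most $5\sqrt D$ heavy edges. Delete them from $\Gamma-K$ to obtain a graph $\Gamma'$. After subtracting a gradient from $z$, we may assume that its restriction $y$ to $\Gamma'$ is a circulation. Extend $y$ by zero to a circulation on $\Gamma$.

An isolated square with $y(Q)\ne0$ must lie in $T(z)$, contain a heavy edge, or meet $K$. By \eqref{eq:meet}, each edge of $\Gamma'$ lies in at most $7\sqrt D$ such squares. The Cauchy--Schwarz inequality gives $\sum_Qy(Q)^2\le28\sqrt D\|y\|^2$. Comparing with \eqref{eq:gap}, we get $y=0$.

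Thus $z$ is supported on heavy edges. Each edge of its support lies in at least $D-\eta-6\sqrt D>0.9D$ isolated squares that avoid $K$ and contain no other heavy edge. All these squares belong to $T(z)$, so the support has at most one edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Condition \ref{E1} follows from Lemmas~\ref{lem:links} and~\ref{lem:removable}, and \ref{E3} from Lemma~\ref{lem:free}. Put $t=0.9\theta D$ and $m=1.1\theta d$. The first sentence of \ref{E2} follows from Lemmas~\ref{lem:free} and~\ref{lem:links}(iii).

For the second, let $B$ be a $(0.9t-6)$-rich set of at most $m$ edges, and let $U$ be the set of their endpoints. Put $S_v=\{a:va\in B\}$ and $\Delta=\max_v|S_v|$. By Lemma~\ref{lem:basic}, we can order $U$ so that each vertex has at most $L^2$ later neighbors in $\Gamma$. Treating the earlier and later end of each edge separately gives
\[\sum_v|S_v|^2=\sum_{uv\in B}(|S_u|+|S_v|)\le(2L^2+\Delta)|B|.\]

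We count pairs $(e,Q)$ in which $e\in B$ and $Q$ is an isolated square containing $e$ and another member of $B$. If the other member is opposite to $e$, then $Q\subseteq U$. Such a square is determined by its first vertex and two later neighbors of that vertex, so there are at most $L^4|U|/2\le L^4|B|$ of them. The number of remaining pairs is at most
\[\sum_v\langle\one_{S_v},A_v\one_{S_v}\rangle\le\sum_v\bigl(\rho|S_v|^2+\eta|S_v|\bigr).\]
There are at least $(0.9t-6)|B|$ pairs in all, so
\[0.81\theta D-6\le4L^4+\rho(2L^2+\Delta)+2\eta.\]
Hence $\Delta\ge(0.81-o(1))\theta d>m/2$, as required.
\end{proof}

\section{The relatively hyperbolic regime: proof of Theorem~\ref{thm:boundary}}\label{sec:boundary}

We keep the notation and conclusions of Section~\ref{sec:random}, and assume that $\Gamma$ has no non-trivial automorphism. We now also have $\mu\le L^{-4}$, so $\theta=1-o(1)$. The aim is to recover $H^2_c(X)$ from the topology of the boundary, after which Propositions~\ref{prop:code} and~\ref{prop:rebuild} apply again. All cohomology has real coefficients, and for subsets of boundaries we use \v{C}ech cohomology.

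\subsection{The peripheral structure}

The \emph{thick} subsets of $V$ form the smallest family that contains the induced squares and is closed under two operations: adding a vertex that has two non-adjacent neighbors in the set, and taking the union of two members whose intersection is not a clique. If $V$ is not thick, then $W_\Gamma$ is hyperbolic relative to the subgroups $W_J$ with $J$ a maximal thick set, and these subgroups are one-ended \cite{BHS}. A thick set of $k$ vertices spans at least $2k-4$ edges \cite[Theorem 1.4]{BCF}.

\begin{lem}\label{lem:thick}
A.a.s.\ every thick set has at most $L$ vertices, and every free edge lies in at most $D/L^3$ maximal thick sets with more than four vertices.
\end{lem}

\begin{proof}
Fix a pair $ab$ and $k\ge5$. Consider the subgraphs with $k$ vertices, including $a$ and $b$, and with $2k-5$ edges, none of them $ab$. Their expected number is
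\[\nu_k=\binom{n-2}{k-2}\binom{\binom k2-1}{2k-5}p^{2k-5}\le d\mu\,(C_0k\mu)^{k-4}\]
for an absolute constant $C_0$. Each operation at most doubles the largest size present, so a thick set of size greater than $L$ yields one with size in $(L,2L]$. Since $n^2\sum_{L<k\le2L}\nu_k=o(1)$, the first assertion follows.

Distinct maximal thick sets meet in a clique. If they contain a free edge $ab$, they therefore meet exactly in $ab$, and so they give edge-disjoint subgraphs of the above kind. Put $\nu=\sum_{5\le k\le L}\nu_k=O(D/L^4)$ and $s=\lceil D/L^3\rceil$. The probability that $s$ edge-disjoint such subgraphs are present is at most $\nu^s/s!=o(n^{-2})$.
\end{proof}

Assume the conclusion of Lemma~\ref{lem:thick}. A \emph{peripheral} is a coset $P=gW_J$ with $J$ maximal thick. It is \emph{large} if $|J|>4$, and otherwise it is an isolated flat. Every flat lies in a peripheral. At most $L^2$ isolated flats of a given peripheral pass through a given vertex, because an isolated square is determined by a diagonal.

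Let $\partial X$ be the visual boundary and let $Z$ be the Bowditch boundary, so that $X\cup Z$ is a compact metrizable space. Every orbit in $Z$ is dense. We use two further known facts.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} The identity of $X$ extends to a continuous surjection $q\colon X\cup\partial X\to X\cup Z$. It collapses the visual boundary $\partial P$ of each peripheral to a point $\xi_P$ and makes no other identifications; see Tran \cite{Tran}.
\item\label{B2} The diameter in $X\cup Z$ of a geodesic of the Cayley graph tends to zero, uniformly, as its distance from a fixed vertex tends to infinity. This is Karlsson's lemma \cite{Kar} combined with Gerasimov's Floyd map \cite{Ger}.
\end{enumerate}

\subsection{Cohomology of the punctured boundary}

For a finite set $A\subseteq Z$, let $C^k_A$ be the space of cellular $k$-cochains on $X$ whose supports accumulate in $Z$ only at points of $A$. Let $H^k_A$ be the cohomology of this complex.

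\begin{lem}\label{lem:push}
Let $k\in\{1,2\}$ and $c\in C^k_A$. If $k=1$, suppose that $\delta c$ has finite support. If $k=2$, suppose that $\langle c,F\rangle=0$ for every isolated flat $F$ that does not accumulate at $A$. Then $c-\delta\beta$ has finite support for some $\beta\in C^{k-1}_A$.
\end{lem}

\begin{proof}
The hypotheses are unaffected by subtracting such a coboundary. So it suffices to fix $\xi\in A$ and find $\beta\in C^{k-1}_{\{\xi\}}$ such that the support of $c-\delta\beta$ does not accumulate at $\xi$.

\smallskip\noindent\textbf{A convex set converging to $\xi$.}
If $\xi=\xi_P$, let $C=P$ and choose a vertex $o\in C$. Otherwise, let $C$ be the smallest convex subcomplex containing the CAT(0) ray from a vertex $o$ to the point $q^{-1}(\xi)$. In this case $C$ is an increasing union of combinatorial intervals $[o,x_i]$, where the $x_i$ are vertices of cubes met by the ray. Vertices of an interval have degree at most $2\omega$ in it. In both cases, then, $C$ has maximum degree at most $L$ and $q^{-1}(\xi)\subseteq\partial C$. Also $C$ accumulates only at $\xi$, by \ref{B1} in the first case and \ref{B2} in the second.

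Let $\pi\colon X\to C$ be the gate map, that is, the combinatorial nearest-point projection. It sends a cell $\tau$ to a cell of $C$ crossed by exactly those walls that cross both $\tau$ and $C$. For a cell $y$ of $C$, the subcomplex $\pi^{-1}(y)$ is convex, and distance to $C$ is a proper function on it. Its visual boundary is therefore disjoint from $\partial C$, so it does not accumulate at $\xi$. On the other hand, each vertex $x$ is joined to $o$ by a geodesic through $\pi(x)$. By \ref{B2}, the sets $\pi^{-1}(y)$ converge to $\xi$ as $y$ tends to infinity.

Choose a large ball about $o$, and call a cell $y$ of $C$ \emph{remote} if it misses that ball. For remote $y$, we may assume that $\pi^{-1}(y)$ does not accumulate at $A$ and, if $k=1$, that $\delta c$ vanishes on it. In particular, $c$ has finite support on $\pi^{-1}(y)$.

\smallskip\noindent\textbf{Clearing the fibers.}
We proceed in rounds $j=0,\dots,k$. In round $j$, for each remote $j$-cell $y$, we make $c$ vanish on all $k$-cells with projection $y$. We do so by subtracting the coboundary of a cochain supported on finitely many cells with projection $y$. This alters $c$ only on cells whose projection contains $y$. So it disturbs neither the earlier rounds nor the other $j$-cells. The sum $\beta$ of all the cochains used has finite support over each cell of $C$, so it lies in $C^{k-1}_{\{\xi\}}$. At the end $c$ vanishes over all remote cells, so its support does not accumulate at $\xi$.

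It remains to treat one remote $j$-cell $y$, say of type $I$. Every cell with projection $y$ has a \emph{floor}, namely its subcell parallel to $y$ that is nearest to $C$. Among the cells with projection $y$ in the support of $c$, choose one whose floor $b$ is farthest from $C$. Let $K$ be the set of $a\in V\setminus I$ such that, for some vertex $g$ of $b$, the vertex $ga$ is no farther from $C$ than $g$ is. At each $g$, at most $\omega$ generators decrease the distance to $C$. At most $L$ preserve it, since the corresponding $1$-cells project to $1$-cells of $C$ at $\pi(g)$. Hence $|K|\le4(L+5)\le10L$, and $K$ is removable by Lemma~\ref{lem:removable}. The cells with floor $b$ are those that contain $b$ and have type avoiding $K$.

Consider a face (if $k=1$) or an isolated flat (if $k=2$) that contains $b$ and has type avoiding $K$. Each of its walls either crosses $b$, or has $b$ and $C$ on the same side. So it lies in $\pi^{-1}(y)$, and by hypothesis $c$ sums to zero around the face or over the flat. Its $k$-cells not containing $b$ either project to a proper subcell of $y$, or have projection $y$ and a floor farther from $C$. In both cases $c$ vanishes on them. So the $k$-cells containing $b$ have total contribution zero. We use this as follows.
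\begin{itemize}
\item If $j=k$, we get $c(b)=0$, because such a face or flat exists. So $c$ already vanishes over $y$.
\item If $j=0$ and $k=1$, the values of $c$ on the $1$-cells with floor $b$, directed away from $b$, agree along the edges of $\Gamma-K$. By Lemma~\ref{lem:free} they are all equal.
\item If $j=0$ and $k=2$, the values of $c$ on the faces with floor $b$ form a cochain $z$ on $\Gamma-K$ with $T(z)=\emptyset$. So $z$ is a gradient.
\item If $j=1$ and $k=2$, write $I=\{v\}$. The faces with floor $b$ are indexed by $N(v)\setminus K$, and we orient them compatibly with $b$. Their values agree along each edge of $G_v$ whose square avoids $K$. By \eqref{eq:meet}, this excludes at most $10L$ edges at each vertex of $N(v)\setminus K$. The remaining graph is connected, by Lemma~\ref{lem:links} and \eqref{eq:mixing}. So the values are all equal.
\end{itemize}
In the last three cases, $c$ agrees on the cells with floor $b$ with the coboundary of a cochain supported on $(k-1)$-cells with floor $b$. Subtract this coboundary. Any other cell with projection $y$ that is affected contains $b$, so its floor is nearer to $C$. There are only finitely many possible floors within a given distance of $C$, so repeating this step clears all cells with projection $y$.
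\end{proof}

For $c\in H^2_c(X)$, let $\Pi(c)$ be the finite set of points $\xi_P$ such that the restriction of $c$ to $H^2_c(P)$ is non-zero.

\begin{prop}\label{prop:punctured}
For finite $A\subseteq Z$ there are isomorphisms
\[H^1(Z\setminus A)\cong\{c\in H^2_c(X):\Pi(c)\subseteq A\},\]
compatible with enlarging $A$. Hence every homeomorphism $h$ of $Z$ induces a linear automorphism $h_*$ of $H^2_c(X)$ with $\Pi(h_*c)=h(\Pi(c))$.
\end{prop}

\begin{proof}
Put $Y=\partial X\setminus q^{-1}(A)$, and let $U$ range over the open neighborhoods of $Y$ in $X\cup Y$. The visual boundary is a $Z$-set in $X\cup\partial X$, so each inclusion $U\cap X\subseteq U$ is a homotopy equivalence. By tautness and the contractibility of $X$,
\[H^1(Y)=\varinjlim H^1(U\cap X)=\varinjlim H^2(X,U\cap X)=H^2_A.\]
For the last equality, note that the sets $X\setminus U$ are exactly the closed subsets of $X$ that accumulate only at $A$, and that this family is stable under taking closed bounded neighborhoods. In the same way $H^1(\partial P)=H^2_c(P)$. These identifications commute with restriction to $P$ when $\xi_P\notin A$.

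The map $q\colon Y\to Z\setminus A$ is proper. Its fibers are connected, because the peripherals are one-ended. The low-degree terms of the Leray spectral sequence \cite[Chapter IV]{Bre} therefore identify $H^1(Z\setminus A)$ with the classes in $H^1(Y)$ that vanish on every fiber. These are the classes in $H^2_A$ whose restriction to $H^2_c(P)$ is zero whenever $\xi_P\notin A$. By Lemma~\ref{lem:push} with $k=2$, every such class comes from $H^2_c(X)$. By the same lemma with $k=1$, the map $H^2_c(X)\to H^2_A$ is injective. This proves the first statement, and the second follows by taking the direct limit over $A$.
\end{proof}

\subsection{Homeomorphisms permute the free faces}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Let $h$ be a homeomorphism of $Z$. We identify each peripheral $P$ with $\xi_P$. Call $P$ \emph{simple} if the restriction $H^2_c(X)\to H^2_c(P)$ has rank one. The kernel of this map is $\{c:\xi_P\notin\Pi(c)\}$, so $h$ permutes the simple peripherals by Proposition~\ref{prop:punctured}.

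Suppose that a simple peripheral $P$ contains an isolated flat $F$ detecting some class $c$. We claim that $P=F$. The translates of $c$ under the stabilizer of $P$ restrict to non-zero multiples of $c|_P$. So all translates of $F$ under this stabilizer detect $c$, and there can be only finitely many of them. If $P$ and $F$ have types $J$ and $Q$, then $W_Q$ has finite index in $W_J$. Lemma~\ref{lem:parallel} now gives $P=F$.

Let $\sigma$ be a free face. The set $\Pi([\one_\sigma])$ consists of peripherals containing $\sigma$. By Lemma~\ref{lem:thick}, at most $D/L^3$ of its members are large. The others are precisely the peripheral flats through $\sigma$. They are simple, and there are at most $1.1D$ of them. Let $\mathcal E$ be the family of isolated flats contained in the $h$-images of the large members. At most $D/L$ flats of $\mathcal E$ pass through any vertex. An isolated flat outside $\mathcal E$ that detects $h_*[\one_\sigma]$ lies in the image of one of the other members, and by the claim it equals that image. So Proposition~\ref{prop:code} applies, and $h_*[\one_\sigma]$ is represented by a multiple of $\one_{\phi(\sigma)}$ for a unique face $\phi(\sigma)$. As before, this face is free, and using $h^{-1}$ shows that $\phi$ permutes the free faces.

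If a peripheral flat $F$ contains $\sigma$, then $h(F)\in\Pi([\one_{\phi(\sigma)}])$, so $h(F)$ is a peripheral containing $\phi(\sigma)$. All but at most $D/L$ of the isolated flats through $\sigma$ are peripherals. All but at most $D/L^3$ of the peripherals through $\phi(\sigma)$ are isolated flats. Hence $\phi$ sends stars to $(t-2D/L)$-rich sets, and so does $\phi^{-1}$. Since $t=(0.9-o(1))D$, Proposition~\ref{prop:rebuild} shows that $\phi$ is induced by a cubical automorphism. As in Section~\ref{sec:ggt}, this is a left translation by some $w\in W_\Gamma$.

Let $F$ be a peripheral flat containing a free face. It contains infinitely many free faces, and both $h(F)$ and $wF$ contain all their images. Distinct peripherals have bounded intersection, so $h(\xi_F)=w\xi_F$. Such points $\xi_F$ form a non-empty invariant subset of $Z$, which is therefore dense. Thus $h=w$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

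An abundance of isolated flats does not by itself give our conclusions. In the graph of the $3$-cube, all squares are isolated and all edges are free. Its RACG is the reflection group of the ideal right-angled octahedron. This is an arithmetic lattice, so it has infinite index in its quasi-isometry group \cite{Sch}, and its Bowditch boundary is a sphere. Condition \ref{E1} fails for this graph: there is a cochain that is non-zero on exactly two opposite squares.

We have not optimized the powers of $\log n$ or the constant $\frac14$, but the exponents are the limits of the method. For $p\ll n^{-2/3}$ most edges lie in no square, and for $p\gg\sqrt{(\log n)/n}$ there are no isolated squares. We expect Theorem~\ref{thm:main} to remain true down to $p=(1+\varepsilon)(\log n)/n$. That range includes hyperbolic groups, so a proof would need a substitute for flats.

For Theorem~\ref{thm:boundary}, on the other hand, we expect the exponent $2/3$ to be sharp. Is the Bowditch boundary a.a.s.\ a Menger curve when $n^{-1+\varepsilon}\le p\le n^{-2/3-\varepsilon}$? A positive answer would give a phase transition from a homogeneous boundary to a rigid one, inside a range where the divergence is always exponential.

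\end{document}
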